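\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{stmaryrd,mathptmx}
\usepackage[text={6.5in,9in}]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1 }\em}{\smallskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\def\LTF{{\sf LTF}}
\def\MAJ{{\sf MAJ}}
\def\SYM{{\sf SYM}}
\def\PAR{{\sf PAR}}
\def\P{{\sf P}}
\def\ENP{{\sf E}^{\sf NP}}
\def\NTIME{{\sf NTIME}}
\def\poly{\mathrm{poly}}
\def\e{\mathbf{e}}
\def\F{{\mathbb F}}
\def\G{{\cal G}}
\def\U{{\cal U}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\ind}[1]{\llbracket #1\rrbracket}

\title{Super-Cubic Lower Bounds\\ for Depth-Two and Depth-Three Threshold Circuits}
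\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Threshold circuits with two or three layers are among the simplest neural networks for which no super-polynomial lower bound is known. Kane and Williams proved lower bounds of about $n^{3/2}$ gates and $n^{5/2}$ wires for functions in $\P$. For functions in $\ENP$, the depth-two records have since reached $n^{5/2-\varepsilon}$ gates (Chen, Tal, and Wang) and about $n^3$ wires (Nag).

We prove super-cubic lower bounds for functions in $\ENP$.
\begin{itemize}
\item Depth-two threshold circuits with arbitrary weights need $n^{7/2}/\poly(\log n)$ wires and $n^{5/2}/\poly(\log n)$ gates, even to be correct on $51\%$ of the inputs. The same bounds hold for exact computation by a majority vote of such circuits.
\item Depth-three circuits of unweighted majority gates need $n^{7/2}/\poly(\log n)$ gates and $n^{9/2}/\poly(\log n)$ wires, for infinitely many $n$. This remains true with arbitrary symmetric gates in the middle layer and arbitrary threshold gates at the bottom.
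\end{itemize}
The main step is to take a second difference of one Fourier phase of the circuit, under a random restriction. The first result then follows from a known rigidity theorem. The second also uses an exact counting algorithm, which recovers a histogram with $W$ bins from roughly $\sqrt W$ of its moments.
\end{abstract}

\section{Introduction}

A \emph{linear threshold function} (LTF) compares a real-weighted sum of its Boolean inputs with a real threshold. We study small-depth circuits of such gates. A \emph{bottom gate} is an LTF of the input variables, and a \emph{middle gate} reads bottom gates and input variables. An $\LTF\circ\LTF$ circuit has one middle gate, which is an LTF and gives the output. A $\MAJ\circ\LTF\circ\LTF$ circuit has many middle gates, followed by an output LTF with integer weights. The sum of the absolute values of these weights is the \emph{top weight}, and is polynomially bounded. The output gate may read any earlier gate or variable.

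Kane and Williams~\cite{KW16} proved that an $\LTF\circ\LTF$ circuit agreeing with Andreev's function on a $(1/2+\gamma)$-fraction of inputs needs $\Omega(\gamma^3n^{3/2}/\log^3n)$ gates and $\Omega(\gamma^3n^{5/2}/\log^{7/2}n)$ wires. They obtained the same powers of $n$ for $\MAJ\circ\LTF\circ\LTF$. All later increases in these exponents have been for functions in $\ENP$, the class of languages decidable in $2^{O(n)}$ time with an {\sf NP} oracle. At depth two, the best bounds are $n^{5/2-\varepsilon}$ gates, by Chen, Tal, and Wang~\cite{CTW26}, and $n^3/\poly(\log n)$ wires, by Nag~\cite{Nag26}. Section~\ref{prelim} gives more history.

\subsection{Our Results}

Our theorems charge only for the bottom layer: ``gates'' means bottom gates, and ``wires'' means wires entering bottom gates. This only strengthens the statements. We have not optimized the logarithmic factors.

Our first result raises the wire record for depth two by a factor of about $\sqrt n$.

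\begin{theorem}\label{depth2}
There is an $f\in\ENP$ such that for all large $n$ and all $\gamma\in[1/n,1/2]$, every $\LTF\circ\LTF$ circuit that agrees with $f$ on at least a $(1/2+\gamma)$-fraction of $n$-bit inputs has more than $\gamma n^{7/2}/\log^{30}n$ wires and more than $\gamma n^{5/2}/\log^{30}n$ gates.
\end{theorem}

The same function is hard for majority votes of depth-two circuits.

\begin{theorem}\label{depth3}
For every constant $c$ and all large $n$, every $\MAJ\circ\LTF\circ\LTF$ circuit of top weight at most $n^c$ that computes $f$ on $n$-bit inputs has more than $n^{7/2}/\log^{30}n$ wires and more than $n^{5/2}/\log^{30}n$ gates.
\end{theorem}

\paragraph{Another Factor of $n$ for Majority Circuits.} A $\SYM_B$ gate applies an arbitrary Boolean function to a weighted sum of its inputs, with integer weights in $[-B,B]$. Symmetric gates, and majority gates with negated inputs, are $\SYM_1$ gates. With such gates in the middle layer we can prove much more.

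\begin{theorem}\label{sym}
For every constant $c$ there is an $f'\in\ENP$ such that the following holds for infinitely many $n$. For all $1\le B\le n$, every $\MAJ\circ\SYM_B\circ\LTF$ circuit of top weight at most $n^c$ that computes $f'$ on $n$-bit inputs has more than $n^{7/2}/(B\log^{42}n)$ gates and more than $n^{9/2}/(B\log^{42}n)$ wires.
\end{theorem}

Taking $B=1$ and $c=5$ gives the next statement, in which all gates and wires are counted and parallel wires are not allowed.

\begin{corollary}
Some language in $\ENP$ requires $n^{7/2}/\log^{42}n$ gates and $n^{9/2}/\log^{42}n$ wires, for infinitely many $n$, both in $\SYM\circ\LTF$ circuits and in depth-three circuits of majority gates with negations.
\end{corollary}

The table compares exponents of $n$, ignoring logarithmic factors, with the best earlier bounds that we know to be stated for functions in $\ENP$. Starred entries follow from Nag's average-case bound and the discriminator lemma~\cite{HMPST93}.

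\begin{center}
\begin{tabular}{l|cc|cc}
 & \multicolumn{2}{c|}{gates} & \multicolumn{2}{c}{wires}\\
 & before & here & before & here\\ \hline
$\LTF\circ\LTF$ & $5/2-\varepsilon$~\cite{CTW26} & $5/2$ & $3$~\cite{Nag26} & $7/2$\\
$\MAJ\circ\LTF\circ\LTF$ & $3/2$~\cite{KW16} & $5/2$ & $3^*$ & $7/2$\\
$\SYM\circ\LTF$ & $5/2-\varepsilon$~\cite{CTW26}; $3$ claimed (see \S\ref{prelim}) & $7/2$ & $3$~\cite{Nag26} & $9/2$\\
unweighted $\MAJ\circ\MAJ\circ\MAJ$ & $3/2$~\cite{KW16} & $7/2$ & $3^*$ & $9/2$
\end{tabular}
\end{center}

Our hard functions, like those of~\cite{CTW26,Nag26}, lie in $\ENP$. We do not improve the exponents known for functions in $\P$. For $\LTF\circ\LTF$ gates, we only replace the $n^{\varepsilon}$ loss of~\cite{CTW26} by a polylogarithmic one. Nag's wire bound holds for every inverse-polynomial advantage, so it remains the better one when $\gamma$ is below roughly $n^{-1/2}$.

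\subsection{Intuition}

Write $\e(t)=\exp(2\pi i t)$. A middle gate is a function of one linear form in the bottom gates $g$. By Fourier expansion, a small circuit for the hard function yields a single \emph{phase} $\e(\sum_g\theta_g g)$ that correlates with it. We fix all but polylogarithmically many inputs at random, and call a bottom gate \emph{live} if it is still non-constant and reads at least two free variables. As in~\cite{KW16}, about $s/\sqrt n$ of $s$ gates are live, and a circuit with $w$ wires has about $w/n^{3/2}$ live gates at most.

A gate that is not live may still depend on one free variable, in a way determined by all the fixed inputs. We remove all such gates at once by applying Cauchy--Schwarz twice. This replaces each gate by a second difference, which is zero unless the gate is live. The hard function is built so that its own second difference is still hard.

Suppose $t$ gates are live. We round each $\theta_g$ at random to a multiple of $1/q$. The rounding errors add like a random walk, so $q\approx\sqrt t$ preserves the correlation. If $q$ is a power of two, the rounded phase is determined by $\F_2$-polynomials of degree less than $q$ in LTFs. These are close to matrices of rank about $2^q$. Since $\ENP$ contains matrices that are rigid up to rank $2^{n/\poly(\log n)}$, we get $t\gtrsim n^2$. This gives $n^{5/2}$ gates and $n^{7/2}$ wires.

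For unweighted middle gates the phase is $\e(\theta S)$, where the integer sum $S$ has about $t$ nonzero terms. Sampling lets a polynomial of degree about $t^{1/3}$ confine $S$ to a window of length $W\approx t^{2/3}$. Interpolating $\e(\theta S)$ on that window would take degree $W$. But to \emph{sum} the phase over a batch of inputs, we only need the histogram of $S$ on the batch. Its entries are integers, and for that reason about $\sqrt W\approx t^{1/3}$ moments determine it. The resulting algorithm beats exhaustive search up to $t\approx n^3$, and Williams' algorithmic method~\cite{Wil13} turns it into a lower bound. That method multiplies several copies of the phase together. All copies have the same $\theta$, so their product still involves only one sum.

\paragraph{Comparison with Earlier Arguments.} Combining random restrictions with the algorithmic method for these circuits is due to Chen, Tal, and Wang~\cite{CTW26}. Nag~\cite{Nag26} charges for the wires that touch free variables. The second difference lets us charge only for gates that read two free variables and are non-constant, which accounts for the extra $\sqrt n$. This use of Cauchy--Schwarz goes back to Babai, Nisan, and Szegedy~\cite{BNS92}. Reducing large weights to a small modulus goes back to~\cite{GHR92}, and the route from rigidity to threshold lower bounds to~\cite{AW17,AC19}.

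Our nested sampling adapts the probabilistic polynomials of Alman and Williams~\cite{AW15}. Alman, Chan, and Williams~\cite{ACW16} combined sampling with Chebyshev polynomials to reach the exponent $1/3$ for detecting whether \emph{some} sum in a batch is large. We need exact counts at that exponent. The fact that few moments determine an integer sequence is familiar from~\cite{KR97,BEK99}. The last part of the proof follows Chen and Williams~\cite{CW19} and Chen, Lyu, and Williams~\cite{CLW20}.

\section{Preliminaries}\label{prelim}

Logarithms are base two, and $\ind{P}$ is $1$ if $P$ holds and $0$ otherwise. Throughout, $m$ is a sufficiently large integer and
\[
\lambda=\log m,\qquad k=\lceil\lambda^2\rceil,\qquad \tau=\lceil\lambda^4\rceil,\qquad n=3km.
\]
Thus $2^{-\Omega(k)}$ and $2^{-\Omega(\tau)}$ are smaller than every inverse polynomial in $n$.

All circuits below have $\poly(n)$ bottom gates. Bottom gates take values in $\{0,1\}$, and middle and output gates take values in $\{\pm1\}$. We regard each input variable as an extra, uncounted bottom gate with one wire. We regard anything read by the output of a depth-three circuit, including the constant $1$, as a middle gate.

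\paragraph{Anti-Concentration and Fourier Expansion.} We use the Littlewood--Offord bound in the following form.

\begin{lemma}[Erd\H{o}s~\cite{Erd45}]\label{LO}
Let $r,j\ge1$, and suppose at least $r-1$ of the reals $v_i$ have $|v_i|\ge v>0$. For uniform bits $y_i$, the sum $\sum_iv_iy_i$ lies in any given interval of length $jv$ with probability $O(j/\sqrt r)$.
\end{lemma}

\begin{lemma}\label{fourier}
Let $C$ be a middle gate that is an LTF, or a $\SYM_B$ gate with $B\le\poly(n)$. There are integers $z_g$, with $|z_g|\le B$ in the second case, such that $C=\sum_\theta c_\theta\,\e(\theta\sum_gz_gg)$ and $\sum_\theta|c_\theta|\le\poly(n)$.
\end{lemma}

\begin{proof}
An LTF on $t$ inputs has integer weights with $\sum_g|z_g|\le P=2^{O(t\log t)}$~\cite{Mur71}. As a function of $\sum_gz_gg$ modulo $2P+1$, it is $+1$ on an interval and $-1$ elsewhere. The Fourier coefficients of such a function have absolute sum $O(\log P)$. For a $\SYM_B$ gate, take $P=Bt$ and bound each of the $2P+1$ coefficients by $1$.
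\end{proof}

\paragraph{Low-Rank Matrices.} We view a function on $\{0,1\}^m$ as a matrix whose rows are indexed by the first $\lfloor m/2\rfloor$ bits. Products and powers of such functions are entrywise. Given factorizations of two matrices, we get a factorization of their sum by adding the inner dimensions, and one of their entrywise product by multiplying the inner dimensions.

\begin{lemma}\label{lowrank}
Every LTF on $\{0,1\}^m$ agrees, outside a $2^{-\tau}$-fraction of inputs, with a matrix product $XY$, where $X$ and $Y$ are $0/1$ matrices and $X$ has $2^\tau$ columns.
\end{lemma}

\begin{proof}
Sort the rows by their contribution to the linear form, so that every column is monotone. Cut them into $2^\tau$ equal consecutive groups, and replace each row by the first row of its group. Each column changes in at most one group.
\end{proof}

The next statement is the main theorem of Huang and Viola, with their parameter $k$ set to $\lceil\lambda^2\rceil$.

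\begin{theorem}[\cite{HV21}]\label{HV}
There is an $h\in\ENP$ such that for all large even $m$, every matrix of rank at most $2^{m/\lambda^5}$ over $\F_2$ agrees with $h$ on at most a $(1/2+2^{-\Omega(\lambda^2)})$-fraction of $\{0,1\}^m$.
\end{theorem}

\paragraph{Tools for the Algorithmic Method.} Section~\ref{sec-sym} uses four standard results.
\begin{itemize}
\item[(T1)] Some unary language lies in $\NTIME[2^\ell]$ but not in $\NTIME[2^\ell/\ell]$~\cite{Zak83}.
\item[(T2)] Every language in $\NTIME[2^\ell]$ has a PCP verifier with running time $\poly(\ell)$, $\ell+O(\log\ell)$ random bits, proof length $2^\ell\poly(\ell)$, perfect completeness, and soundness error $1/10$~\cite{BV14}.
\item[(T3)] There are a constant $\kappa>0$ and a polynomial-time algorithm that maps a Boolean circuit $C$ to a 3CNF $\Phi(Y,Z)$ and an $\F_2$-linear map $E$, with two properties. If $C(r)=1$, then some $Z$ satisfies $\Phi(E(r),Z)$. If $C(r)=0$, then every $Z$ violates at least a $\kappa$-fraction of the clauses of $\Phi(E(r),Z)$. (As in~\cite{CW19}, take $E$ to be a good linear code, and apply a PCP of proximity~\cite{BGHSV06,Din07} to the circuit that tests whether $Y$ encodes an input accepted by $C$.)
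\item[(T4)] An $N\times N^{0.1}$ matrix and an $N^{0.1}\times N$ matrix, with integer entries of $\poly(\log N)$ bits, can be multiplied in $N^2\poly(\log N)$ time~\cite{Cop82,Wil14}.
\end{itemize}

\paragraph{Earlier Threshold Lower Bounds.} Exponential bounds are known at depth two when either layer has small weights~\cite{HMPST93,Nis93,For01}. For unrestricted weights, Impagliazzo, Paturi, and Saks~\cite{IPS97} proved an $\Omega(n^{3/2})$ wire bound. After~\cite{KW16}, nearly quadratic gate bounds for $\ENP$ were proved by Alman, Chan, and Williams~\cite{ACW16} and by Tamaki~\cite{Tam16}. These stood until~\cite{CTW26}, whose bound also covers $\SYM\circ\LTF$, as does that of~\cite{Nag26}. Li, Reichman, Williams, and Wu~\cite{LRWW26} list the gate bound of~\cite{KW16} as the best known at depth three.

Tomar~\cite[Section 1.3]{Tom26} surveys the current situation, including logarithmic improvements to~\cite{KW16} for functions in $\P$. That survey also reports an unrefereed claim of near-cubic gate bounds for $\SYM\circ\LTF$. We have not seen that work and cannot compare methods, but Theorem~\ref{sym} exceeds the claimed bound. Tomar's conditional exponential bounds for top gates that are exact sums, or sums modulo a fixed prime, do not apply to a threshold or general symmetric top gate.

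\section{Random Restrictions and Second Differences}

All our hard functions have the following form. As in Andreev's function, the block parities let it survive a random restriction.

\begin{definition}[The Function $F_h$]
Let $h:\{0,1\}^m\to\{0,1\}$. The $n$-bit input of $F_h$ consists of $m$-bit blocks $x_l,a_l,b_l$ for $l\in[k]$, and
\[
F_h(x,a,b)=\bigoplus_{l=1}^k\big(h(x_l)\wedge\PAR(a_l)\wedge\PAR(b_l)\big),
\]
where $\PAR$ is parity. We write $H=(-1)^h$ and $F=(-1)^{F_h}$.
\end{definition}

A random restriction $\rho$ leaves one uniformly chosen variable free in each of the $2k$ blocks $a_l,b_l$, independently, and sets the other variables of these blocks to uniform bits. We also choose $x$ uniformly. Given $(x,\rho)$, we index the completions by $\alpha,\beta\in\{0,1\}^k$, where $\alpha_l=\PAR(a_l)$ and $\beta_l=\PAR(b_l)$. Uniform $\alpha$ and $\beta$ then give a uniform input.

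A bottom gate is \emph{live} at $(x,\rho)$ if it has nonzero weight on at least two free variables and is a non-constant function of $(\alpha,\beta)$. A gate that is not live depends only on $\alpha$ or only on $\beta$. The next lemma is a variant of the two restriction lemmas of~\cite{KW16}.

\begin{lemma}\label{live}
In a circuit with $s$ gates and $w$ wires, the expected number of live gates is
\[O\big(\min\{s\lambda^3/m^{1/2},\ w\lambda^2/m^{3/2}\}\big).\]
\end{lemma}

\begin{proof}
Fix $x$ and a bottom gate. Let $v_1,\dots,v_p$ be its nonzero weights on the variables of $a$ and $b$, with $|v_1|\ge\dots\ge|v_p|$. Condition on the set of free variables, and suppose that the $r$th variable is the first free one in this order. The free variables move the linear form within a range of length at most $2k|v_r|$. So the gate is non-constant only if the contribution of the fixed variables lies in a certain interval of that length. The first $r-1$ variables are fixed, so Lemma~\ref{LO} bounds the probability of this by $O(k/\sqrt r)$.

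The $r$th variable is free together with another of the $p$ variables with probability at most $\frac1m\min\{1,p/m\}$. Summing over $r$, the gate is live with probability $O\big(\frac{k\sqrt p}{m}\min\{1,p/m\}\big)$. This is $O(k^{3/2}/m^{1/2})$ because $p\le2km$. It is also $O(kp/m^{3/2})$ because $\min\{1,p/m\}\le\sqrt{p/m}$. Now sum over the gates.
\end{proof}

We next pass from the circuit to one phase.

\begin{lemma}\label{phase}
Consider a circuit whose middle gates are as in Lemma~\ref{fourier}, and let $\G$ be the event that at most $t$ gates are live at $(x,\rho)$. Suppose that either
\begin{itemize}
\item[(i)] the circuit has depth two, it agrees with $F_h$ on at least a $(1/2+\gamma)$-fraction of inputs for some $\gamma\ge n^{-2}$, and $\Pr[\G]\ge1-\gamma$; or
\item[(ii)] the circuit has depth three and top weight $\poly(n)$, it computes $F_h$, and $\Pr[\G]\ge1/2$.
\end{itemize}
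Then for some real $\theta$, and the integer weights $z_g$ of some middle gate,
\begin{equation}\label{eq-phase}
\E_{x,\rho}\Big[\ind{\G}\cdot\Big|\E_{\alpha,\beta}F\cdot\e\big(\theta{\textstyle\sum_g}z_gg\big)\Big|^4\Big]\ge1/\poly(n).
\end{equation}
\end{lemma}

\begin{proof}
We first find a middle gate $C$ with $|\E[\ind{\G}FC]|\ge1/\poly(n)$. In case (i), the output gate has $\E[\ind{\G}FC]\ge2\gamma-\gamma$. In case (ii), the output is the sign of a nowhere-zero sum $\sum_jt_jC_j$, with integers $t_j$ and $\sum_j|t_j|\le\poly(n)$. Hence $F\sum_jt_jC_j\ge1$ everywhere. Multiplying by $\ind{\G}$ and averaging shows that some $C_j$ works; this is the discriminator argument of~\cite{HMPST93}.

By Lemma~\ref{fourier}, some $\theta$ has $|\E[\ind{\G}F\e(\theta\sum_gz_gg)]|\ge1/\poly(n)$. Since $\G$ depends only on $(x,\rho)$, Jensen's inequality gives~\eqref{eq-phase}.
\end{proof}

For a complex function $G(\alpha,\beta)$, define
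\[
\Box(G)=\E_{\alpha,\alpha',\beta,\beta'}G(\alpha,\beta)\,\overline{G(\alpha',\beta)}\,\overline{G(\alpha,\beta')}\,G(\alpha',\beta').
\]
This quantity does not change when $G$ is multiplied by a unit-modulus function of $\alpha$ alone or of $\beta$ alone. Two applications of Cauchy--Schwarz give
\begin{equation}\label{eq-box}
\Box(G)=\E_{\beta,\beta'}\Big|\E_\alpha G(\alpha,\beta)\overline{G(\alpha,\beta')}\Big|^2\ge\Big(\E_\alpha\big|\E_\beta G\big|^2\Big)^2\ge|\E G|^4\ge0.
\end{equation}

Call a tuple $(\rho,\alpha,\alpha',\beta,\beta')$ a \emph{square}. For a fixed square, let $I=\{l:\alpha_l\ne\alpha'_l\text{ and }\beta_l\ne\beta'_l\}$. For each bottom gate $g$, define two functions of $x$:
\[
\Delta_g=g(\alpha,\beta)-g(\alpha',\beta)-g(\alpha,\beta')+g(\alpha',\beta'),\qquad
\Lambda_g=\ind{g\text{ is live at }(x,\rho)}.
\]
The function $\Delta_g$ is a signed sum of four LTFs of $x$. It satisfies $|\Delta_g|\le2$, and it vanishes wherever $\Lambda_g$ does. The function $\Lambda_g$ is either identically zero or a difference of two LTFs of $x$, obtained by setting the free variables to maximize and to minimize the linear form of $g$.

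\begin{lemma}\label{square}
Let $\omega(x,\rho)\in[0,1]$, and suppose $\E_{x,\rho}\big[\omega\cdot\Box(F\cdot\e(\theta\sum_gz_gg))\big]\ge1/\poly(n)$. Then there is a square with $|I|\ge k/8$ such that, for $S=\sum_gz_g\Delta_g$,
\[
\Big|\E_x\Big[\omega(x,\rho)\,\e(\theta S(x))\prod_{l\in I}H(x_l)\Big]\Big|\ge1/\poly(n).
\]
\end{lemma}

\begin{proof}
The product of $F$ over the four corners of a square is $\prod_l(-1)^{h(x_l)(\alpha_l+\alpha'_l)(\beta_l+\beta'_l)}=\prod_{l\in I}H(x_l)$. So the quantity in the hypothesis is the average, over squares, of the displayed expectation. Each $l$ lies in $I$ independently with probability $1/4$. Hence the squares with $|I|<k/8$ contribute only $2^{-\Omega(k)}$.
\end{proof}

\section{Lower Bounds for Arbitrary Weights}

We now round the phase to a small modulus. The correlation in~\eqref{eq-phase} is only inverse-polynomial, so a small pointwise error could destroy it. We therefore round in such a way that the expected error is a positive factor, independent of the values of the gates.

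\begin{lemma}\label{round}
Suppose~\eqref{eq-phase} holds, and let $q\ge4$ be an integer with $q^2\ge t$. Then there are integers $z'_g$ with
\[
\E_{x,\rho}\Box\big(F\cdot\e({\textstyle\sum_g}z'_gg/q)\big)\ge1/\poly(n).
\]
\end{lemma}

\begin{proof}
Independently for each $g$, choose $z'_g$ from $\{\lfloor q\theta z_g\rfloor,\lfloor q\theta z_g\rfloor+1\}$, and put $\eta_g=z'_g/q-\theta z_g$. One possible value of $\eta_g$ lies in $[-1/q,0]$ and the other in $(0,1/q]$. So we can choose the probabilities to make $\E\sin(\pi\eta_g)=0$. Then, whether $g=0$ or $g=1$,
\[
\E_{z'}\e\big(\eta_g(g-1/2)\big)=\E\cos(\pi\eta_g)=:c_g\ge\cos(\pi/q).
\]

Fix $(x,\rho)\in\G$. Let $G=F\cdot\e(\theta\sum_gz_gg)$ and $G_{z'}=G\cdot\prod_{g\text{ live}}\e(\eta_g(g-1/2))$. Then $\E_{z'}G_{z'}=\big(\prod_{g\text{ live}}c_g\big)G$, and this product is at least $\cos(\pi/q)^{q^2}=\Omega(1)$.

The function $F\cdot\e(\sum_gz'_gg/q)$ differs from $G_{z'}$ by a constant of modulus one, and by the factors $\e(\eta_gg)$ of the gates that are not live. Each such factor depends only on $\alpha$ or only on $\beta$. By~\eqref{eq-box} and convexity,
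\[
\E_{z'}\Box\big(F\cdot\e({\textstyle\sum_g}z'_gg/q)\big)=\E_{z'}\Box(G_{z'})\ge\Big|\E_{z'}\E_{\alpha,\beta}G_{z'}\Big|^4\ge\Omega(1)\cdot\Big|\E_{\alpha,\beta}G\Big|^4.
\]
For $(x,\rho)\notin\G$ the left side is nonnegative. Average over $(x,\rho)$, and fix the best $z'$.
\end{proof}

\begin{reminder}{Theorems~\ref{depth2} and~\ref{depth3}}
Some $f\in\ENP$ needs more than $\gamma n^{7/2}/\log^{30}n$ wires and more than $\gamma n^{5/2}/\log^{30}n$ gates to be computed with advantage $\gamma\ge1/n$ in $\LTF\circ\LTF$. The same bounds, without the factor $\gamma$, hold for exact computation in $\MAJ\circ\LTF\circ\LTF$.
\end{reminder}

\begin{proof}
Let $h$ be the function of Theorem~\ref{HV}. On a given input length, $f$ applies $F_h$ to the longest prefix of length $n=3km$ with $m$ even. Clearly $f\in\ENP$. The prefix is at least a constant fraction of the input, and the other bits of a circuit can be fixed without lowering its agreement. So it suffices to rule out circuits for $F_h$ with $O(\gamma n^{5/2}/\lambda^{30})$ gates or $O(\gamma n^{7/2}/\lambda^{30})$ wires, where $\gamma\ge n^{-2}$. In the depth-three case we put $\gamma=1/2$.

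Suppose there is such a circuit. Let $q$ be the largest power of two not exceeding $m/\lambda^{10}$, and let $t=q^2$. Since $n=\Theta(m\lambda^2)$, Lemma~\ref{live} bounds the expected number of live gates by $O(\gamma m^2/\lambda^{21})=o(\gamma t)$. By Markov's inequality, $\Pr[\G]\ge1-\gamma$.

Apply Lemmas~\ref{phase} and~\ref{round}, and then Lemma~\ref{square} with $\omega=1$. By averaging, fix all blocks $x_l$ except one with $l\in I$. We obtain
\[
\Big|\E_{u\in\{0,1\}^m}H(u)\,\e(S(u)/q)\Big|\ge1/\poly(n),
\]
where $S$ is an integer combination of $\poly(n)$ LTFs of $u$. Replace each of these LTFs by its approximation from Lemma~\ref{lowrank}. This changes $S$ on a $\poly(n)2^{-\tau}$-fraction of inputs, so the inequality survives. Now $S$ is an integer matrix of rank $2^{O(\tau)}$. By adding a multiple of $q$ we may assume $S\ge q$ everywhere.

Since $\e(S/q)=\sum_{j=0}^{q-1}\e(j/q)\ind{S\equiv j\bmod q}$, some matrix $M=\ind{S\equiv j\bmod q}$ has $|\E[HM]|\ge1/\poly(n)$. As $q$ is a power of two, Lucas' theorem gives
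\[
M\equiv\binom{S-j-1}{q-1}\pmod2.
\]
The right side is an integer matrix and a polynomial of degree $q-1$ in $S$. Its rank over the rationals is therefore $2^{O(q\tau)}=2^{O(m/\lambda^6)}$. Reducing an integer matrix modulo $2$ cannot increase its rank, so the same bound holds for $M$ over $\F_2$.

Finally, $M=(1-(-1)^M)/2$. Hence $h$ agrees with one of the matrices $M$, $1-M$, $0$, $1$ on a $(1/2+1/\poly(n))$-fraction of inputs. This contradicts Theorem~\ref{HV}.
\end{proof}

The proof used the middle gates only through Lemma~\ref{fourier}. So both theorems also hold with $\SYM_B$ middle gates, for every $B\le\poly(n)$.

\section{Lower Bounds for Symmetric Middle Gates}\label{sec-sym}

We prove Theorem~\ref{sym} in three steps. A small circuit for $F_h$ gives an approximation of $H$ of a special form. Polynomials in such approximations can be summed faster than by exhaustive search. These two facts contradict the nondeterministic time hierarchy, unless some $F_h$ in $\ENP$ is hard.

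Fix $c$. Call a circuit \emph{small} if, for some $1\le B\le n$, it is a $\MAJ\circ\SYM_B\circ\LTF$ circuit of top weight at most $n^c$ with at most $n^{7/2}/(B\log^{42}n)$ gates or at most $n^{9/2}/(B\log^{42}n)$ wires. Set
\[
L=m^3/\lambda^{30},\qquad d=\lceil\log(2L)\rceil,\qquad W=\lfloor m^2/\lambda^{15}\rfloor.
\]
A matrix has \emph{width} $r$ if it is given as $XY/\nu$, where $X$ and $Y$ are integer matrices, $X$ has $r$ columns, and $\nu$ is a positive integer.

\begin{definition}
A \emph{term} is a pair $(A,V)$ of matrices, where $A$ has width at most $2^{m/\sqrt\lambda}$, $V$ has width at most $2^{2\tau}$ and denominator $1$, and all integers in the factorizations have at most $m^2$ bits. The term is \emph{regular at $u$} if $A(u)=0$, or if $A(u)=1$ and $|V(u)|\le W$.

An \emph{expansion} with frequency $\theta$ is a list of at most $2^{4\lambda^2}$ terms $(A_j,V_j)$ with complex coefficients $|c_j|\le1$. Its value is
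\[
P(u)=\mathrm{Re}\sum_jc_j\ind{A_j(u)=1}\,\e(\theta V_j(u)).
\]
It is regular at $u$ if all its terms are.
\end{definition}

\subsection{From Circuits to Expansions}

Fix a square, a real $\theta$, and integers $|z_g|\le n$. Define
\begin{equation}\label{eq-psi}
S=\sum_gz_g\Delta_g,\qquad N=\sum_g|z_g|\Lambda_g,\qquad\Psi=(1-2^{-d})^{N}\,\e(\theta S).
\end{equation}
The first factor of $\Psi$ damps the inputs with many live gates. The next lemma uses it to confine $S$ to a short window.

\begin{lemma}\label{sample}
Fix all blocks of $x$ but one, and call the remaining block $u$. There is a random function $\Psi^*$ with $|\Psi^*|\le1$ and $\E\Psi^*(u)=\Psi(u)$ for every $u$. Jointly with it, there is a random list of at most $2^{3\lambda^2}$ terms $(A_v,V)$, with coefficients $|c_v|=1$, such that outside a set of expected density $\poly(n)2^{-\tau}$, all the terms are regular and
\[
\Psi^*=\sum_vc_v\ind{A_v=1}\,\e(\theta V).
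\]
\end{lemma}

\begin{proof}
Let $\U_0$ consist of $|z_g|$ copies of each gate $g$. Obtain $\U_{j+1}$ from $\U_j$ by keeping each element independently with probability $1/2$. Put
\[
N_j=\sum_{g\in\U_j}\Lambda_g,\qquad S_j=\sum_{g\in\U_j}\mathrm{sgn}(z_g)\Delta_g,\qquad U_j=S_j-2S_{j+1},
\]
and let $\Psi^*=\ind{N_d=0}\,\e(\theta S)$. Then $\E\Psi^*=\Psi$. Wherever $N_d=0$ we have $S_d=0$, and so $S=\sum_{j<d}2^jU_j$.

Fix $u$. We claim that, except with probability $O(\tau2^{-\tau})$, the following all hold:
\begin{itemize}
\item[(a)] $N_{2\tau}=0$;
\item[(b)] for $d\le j<2\tau$, if $N_{j+1}=0$ then $N_j\le\tau$;
\item[(c)] for $j<d$, if $N_d=0$ then $|U_j|\le3\tau2^{(d-j)/2}$.
\end{itemize}
Item (a) fails with probability at most $|\U_0|2^{-2\tau}$. Item (b) fails for a given $j$ with probability at most $2^{-\tau}$. For (c), the probability that $N_j>\tau2^{d-j}$ and $N_d=0$ is at most $\exp(-\tau)$. Now condition on any $\U_j$ with $N_j\le\tau2^{d-j}$. Then $U_j$ is a sum of at most $N_j$ terms of magnitude at most $2$, with independent uniform signs. By Hoeffding's inequality it violates the bound in (c) with probability at most $2\exp(-9\tau/8)$. This proves the claim.

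Let $j_0=\lfloor d/3\rfloor$, $V=\sum_{j<j_0}2^jU_j$, and $R=\lceil6\tau2^{d/3}\rceil=O(m/\lambda^6)$. If (c) holds and $N_d=0$, then
\[
|V|=O(\tau2^{2d/3})=O(m^2/\lambda^{16})\le W,\qquad\text{and}\qquad|U_j|\le R\quad\text{for }j_0\le j<d.
\]
The polynomial $\chi_r(y)=\prod_{i=1}^r(1-y^2/i^2)$ equals $1$ at $0$ and vanishes at the other integers of $[-r,r]$. For each integer vector $v=(v_{j_0},\dots,v_{d-1})$ with entries in $[-R,R]$, set
\[
A_v=\prod_{j=d}^{2\tau-1}\chi_\tau(N_j)\cdot\prod_{j=j_0}^{d-1}\chi_{2R}(U_j-v_j),\qquad c_v=\e\Big(\theta\sum_{j=j_0}^{d-1}2^jv_j\Big).
\]
There are at most $(2R+1)^d\le2^{3\lambda^2}$ such vectors.

Assume (a)--(c). If $N_d>0$, then the last $j$ with $N_j>0$ has $d\le j<2\tau$ and $1\le N_j\le\tau$, so every $A_v$ is zero. If $N_d=0$, then the first product is $1$, and $A_v=\ind{U_j=v_j\text{ for all }j_0\le j<d}$. In both cases the pairs $(A_v,V)$ are regular at $u$ and the identity in the lemma holds.

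It remains to bound the widths. Replace every LTF in the $\Delta_g$ and $\Lambda_g$ by its approximation from Lemma~\ref{lowrank}. This affects a $\poly(n)2^{-\tau}$-fraction of inputs. Afterwards $N_j$, $U_j$, and $V$ have width $\poly(n)2^\tau\le2^{2\tau}$, with denominator $1$ and integers of $O(\lambda)$ bits. Each $A_v$ is a product of $O(\tau^2+dR)=O(m/\lambda^5)$ linear factors in these matrices. So it has width $2^{O(\tau m/\lambda^5)}=2^{O(m/\lambda)}$, with integers of $O(m)$ bits.
\end{proof}

\begin{lemma}\label{structure}
Fix $\delta\in(0,1)$. If $m$ is large and $F_h$ has a small circuit, then there is an expansion $P$ such that
\begin{itemize}
\item[(i)] $\E_u|P(u)-H(u)|\le\delta$, and
\item[(ii)] for all but a $2^{-\tau/2}$-fraction of $u$, the expansion is regular at $u$ and $|P(u)|\le2$.
\end{itemize}
Its frequency and coefficients can be taken to have $O(m)$ binary digits.
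\end{lemma}

\begin{proof}
Let $t=L/B$. By Lemma~\ref{live}, the expected number of live gates is $O(m^3/(B\lambda^{31}))=o(t)$. So Lemma~\ref{phase}(ii) gives~\eqref{eq-phase}, with $|z_g|\le B$. On $\G$ we have $N\le L$, and hence $\omega:=(1-2^{-d})^N\ge1/2$. By~\eqref{eq-box}, the hypothesis of Lemma~\ref{square} holds for this $\omega$. We get a square with $|I|\ge k/8$ for which the function $\Psi$ of~\eqref{eq-psi} satisfies
\[
\Big|\E_x\Psi(x)\prod_{l\in I}H(x_l)\Big|\ge\varepsilon,\qquad\varepsilon=1/\poly(n).
\]

We now use Levin's proof of the XOR lemma, in the form given in~\cite{CLW20}. Renumber the blocks so that $I=\{1,\dots,|I|\}$. For $0\le j\le|I|$, let $\varepsilon_j$ be the maximum, over settings of $x_{j+1},\dots,x_k$, of
\[
\Big|\E_{x_1,\dots,x_j}\Psi(x)H(x_1)\cdots H(x_j)\Big|.
\]
Then $1\ge\varepsilon_0\ge\varepsilon_1\ge\dots\ge\varepsilon_{|I|}\ge\varepsilon$. Since $(1-\delta/4)^{k/8}<\varepsilon$, some $j$ has $\varepsilon_j\ge(1-\delta/4)\varepsilon_{j-1}$. Fix $x_{j+1},\dots,x_k$ attaining $\varepsilon_j$, and define
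\[
T(u)=\frac{\zeta}{\varepsilon_{j-1}}\E_{x_1,\dots,x_{j-1}}\Psi(x_1,\dots,x_{j-1},u,x_{j+1},\dots,x_k)\,H(x_1)\cdots H(x_{j-1}),
\]
where $|\zeta|=1$ is chosen so that $\E[HT]=\varepsilon_j/\varepsilon_{j-1}$. By the definition of $\varepsilon_{j-1}$, we have $|T|\le1$ everywhere. Therefore $\E|H-\mathrm{Re}\,T|=1-\E[H\cdot\mathrm{Re}\,T]\le\delta/4$.

Draw $M=\lceil100m/(\delta\varepsilon)^2\rceil$ independent samples. Each consists of uniform $x_1,\dots,x_{j-1}$ and a draw of $\Psi^*$ from Lemma~\ref{sample}, and gives an unbiased estimate of $T$ bounded by $1/\varepsilon$. Let $T'$ be the real part of their mean. By Hoeffding's inequality and a union bound over $u$, with probability at least $3/4$ we have $|T'-\mathrm{Re}\,T|\le\delta/4$ everywhere. By Markov's inequality, with probability at least $3/4$ the exceptional sets of the $M$ samples have total density at most $2^{-\tau/2}$. Fix samples with both properties.

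Concatenate the $M$ lists of terms, scaling their coefficients as in $T'$. There are at most $M2^{3\lambda^2}\le2^{4\lambda^2}$ terms, with coefficients of modulus at most $1/(M\varepsilon)\le1/2$. So this is an expansion $P$. Off the exceptional set it is regular and equals $T'$. On that set $|P|\le2^{4\lambda^2}$, which contributes $o(1)$ to $\E|P-H|$.

Finally, reduce $\theta$ modulo $1$, and round it and the coefficients to $m$ binary places. This changes $P$ by $o(1)$ at every regular point. Both (i) and (ii) follow.
\end{proof}

\subsection{Counting from Few Moments}

The next lemma is the source of the improved exponent. A Chebyshev polynomial isolates the first bin of a histogram up to a small error. Rounding removes that error, so we can go on to the next bin without any loss.

\begin{lemma}\label{peel}
Let $W',Q\ge1$, and let $n_0,\dots,n_{W'}$ be nonnegative integers with sum at most $Q$. They can be computed in time $\poly(W',\log Q)$ from the moments $\sum_vn_vv^j$ for $0\le j\le D$, where $D=\lceil\sqrt{W'}\log(8Q)\rceil$.
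\end{lemma}

\begin{proof}
Let $T_D$ be the Chebyshev polynomial of degree $D$, and put
\[
p(y)=\frac{T_D(1+2(1-y)/W')}{T_D(1+2/W')}.
\]
The denominator is at least $\frac12(1+2/\sqrt{W'})^D\ge\frac122^{D/\sqrt{W'}}\ge4Q$. For $1\le y\le W'$ the numerator lies in $[-1,1]$. So $p(0)=1$, and $|p(y)|\le1/(4Q)$ on $[1,W']$.

Suppose $n_0,\dots,n_{i-1}$ are known. The number $\sum_vn_vp(v-i)$ is a rational linear combination of the given moments. Subtracting the known terms with $v<i$ leaves a number within $1/4$ of $n_i$. Round it, and continue with $i+1$.
\end{proof}

Let $m_0=m-O(\lambda)$. Fixing the last $m-m_0$ bits of an expansion only deletes columns, and gives an expansion on $\{0,1\}^{m_0}$. Put $K=2^{\lceil\lambda^3\rceil}$, and cut the matrix $\{0,1\}^{m_0}$ into $K\times K$ \emph{tiles}.

\begin{lemma}\label{count}
Suppose we are given $\poly(m)$ expansions on $\{0,1\}^{m_0}$ with a common frequency, and a polynomial $Q$ of degree at most $6$ in their values. Assume that the frequency and all coefficients have $\poly(m)$ bits. In deterministic time $2^{m_0-\Omega(\lambda^3)}$ we can compute
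\begin{itemize}
\item a union of tiles $\Gamma$ that includes every tile on which all the expansions are regular, and
\item the number $2^{-m_0}\sum_{r\in\Gamma}Q(r)$, to within $1/m$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider any matrix $XY/\nu$ of width $2^{o(m)}$, with integers of $\poly(m)$ bits. We can compute its sum over every tile in total time $2^{m_0}K^{-2}\poly(m)$, by the grouping method of~\cite{CW16}. Add up the rows of $X$ within each group of $K$ rows, and the columns of $Y$ within each group of $K$ columns. This takes $2^{m/2+o(m)}$ time. Then multiply the two smaller matrices by (T4), after cutting the product into square pieces.

Let $p=\log K$. Put a tile in $\Gamma$ if, for every given term $(A,V)$,
\[
\sum_{\text{tile}}A^2(A-1)^2=0\qquad\text{and}\qquad\sum_{\text{tile}}AV^{2p}\le K^2W^{2p}.
\]
Both summands have width $2^{o(m)}$. A tile on which all terms are regular passes these tests. On a tile that passes, $A$ is $0/1$-valued. Also $|V|\le2W$ wherever $A=1$, because $K^2W^{2p}=(2W)^{2p}$.

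Write each real part as half the sum of a number and its conjugate, and expand $Q$. On $\Gamma$, it becomes a linear combination of $2^{O(\lambda^2)}$ functions $A\cdot\e(\theta V)$. Here $A$ is a product of at most six of the given matrices $A_j$, and $V$ is a signed sum of the corresponding $V_j$. This step uses the common frequency. On $\Gamma$, the matrix $A$ is $0/1$-valued, and $|V|\le12W$ wherever $A=1$.

Fix one such pair $(A,V)$. For a tile in $\Gamma$, let $n_v$ count its entries with $A=1$ and $V+12W=v$. These numbers sum to at most $K^2$, and their $j$th moment is the sum of $A\cdot(V+12W)^j$ over the tile. Lemma~\ref{peel} needs only
\[
j\le D=O(\sqrt W\log K)=O(m/\lambda^{9/2}).
\]
For such $j$, the matrix $A\cdot(V+12W)^j$ has width $2^{O(m/\sqrt\lambda+D\tau)}=2^{O(m/\sqrt\lambda)}$, with integers of $\poly(m)$ bits. So we can compute all these moments for all tiles, recover the $n_v$, and evaluate $\sum_vn_v\e(\theta(v-12W))$ to any $\poly(m)$ number of bits.

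Adding the results gives the required sum. The total time is $2^{m_0}K^{-2}2^{O(\lambda^2)}$.
\end{proof}

\subsection{The Lower Bound}

\begin{reminder}{Theorem~\ref{sym}}
For every constant $c$, some language in $\ENP$ has no small circuit on infinitely many input lengths.
\end{reminder}

\begin{proof}
Suppose that every language in $\ENP$ has small circuits on all large input lengths. Small circuits can be simulated by Boolean circuits of polynomial size, so $\ENP\subseteq\P/\poly$. Let $\cal L$ be the unary language of (T1). We will decide $\cal L$ in nondeterministic time $2^\ell/\ell$.

\emph{The hard function.} Take the verifier of (T2) for $\cal L$, padded to use $m_0=\ell+\lceil c_1\log\ell\rceil$ random bits. For a circuit $\Pi$, let $C_\Pi(r)$ be the verifier's decision on input $1^\ell$ and randomness $r$, when the proof is the truth table of $\Pi$. The bits of the lexicographically first proof that is always accepted can be computed in $\ENP$. Hence there is a constant $c_2$ such that, for large $\ell$:
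\begin{itemize}
\item if $1^\ell\in\cal L$, then some $\Pi$ of size at most $\ell^{c_2}$ has $C_\Pi(r)=1$ for all $r$;
\item if $1^\ell\notin\cal L$, then every $C_\Pi$ accepts at most a $1/10$-fraction of $r$.
\end{itemize}
Apply (T3) to $C_\Pi$, obtaining $E$ and a formula $\Phi$ with $J\le\poly(\ell)$ clauses. Repeating literals if necessary, $\Phi$ has exactly $3J$ literal occurrences, which we call \emph{slots}. Choose a constant $c_3$ so that $m=m_0+\lceil c_3\log\ell\rceil$ satisfies $2^{m-m_0}\ge3J$ for every $\Pi$ of size at most $\ell^{c_2}$. Let the string $i\in\{0,1\}^{m-m_0}$ name slot number $i\bmod3J$. Each slot then has at least $2^{m-m_0}/(6J)$ names.

If $1^\ell\in\cal L$, let $\Pi$ be the first circuit of size at most $\ell^{c_2}$ with $C_\Pi\equiv1$, and let $Z(r)$ be the first assignment satisfying $\Phi(E(r),Z)$. Define $h(r,i)$ to be the value, under $(E(r),Z(r))$, of the variable in the slot named by $i$. If there is no such $\Pi$, let $h=0$.

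The length $n=3km$ is strictly increasing in $\ell$. Consider the language that equals $F_h$ on these lengths and is empty on all others. It is in $\ENP$, since $\Pi$ and $Z(r)$ can be found with {\sf NP} queries of length $2^{O(\ell)}$. By assumption, $F_h$ has a small circuit for all large $\ell$.

\emph{The algorithm.} On input $1^\ell$, guess $\Pi$ of size at most $\ell^{c_2}$, and compute $\Phi$ and $E$. Guess a frequency $\theta$ and, for each $Z$-variable $y$ of $\Phi$, an expansion $P_y$ on $\{0,1\}^{m_0}$, with frequency and coefficients of $O(m)$ bits. These guesses have total length $2^{m/2+o(m)}$.

For a $Y$-variable $y$, its value under $E(r)$ is a parity of bits of $r$, hence a $0/1$ matrix $A$ of width $2$. Put $P_y=1-A-A$. This is an expansion with three terms, each with $V=0$, and it is regular everywhere.

For a negated literal put $P_{\neg y}=-P_y$. Thus a true literal is meant to have value $-1$, and a false one $+1$. Define
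\[
Q(r)=\frac1J\sum_{\text{clauses }(y_1\vee y_2\vee y_3)}\ \prod_{j=1}^3\big(1+P_{y_j}(r)\big)^2\ \ge0.
\]
Run Lemma~\ref{count}. Accept if $\Gamma$ contains at least half of $\{0,1\}^{m_0}$ and the estimate is at most $\kappa/5$. The running time is $2^{m_0-\Omega(\lambda^3)}=2^\ell/\ell^{\omega(1)}$, which also absorbs any $\poly(\ell)$ overhead from the machine model.

\emph{Soundness.} Let $1^\ell\notin\cal L$, and fix any guesses. Suppose $C_\Pi(r)=0$, and set each $Z$-variable $y$ to true exactly when $P_y(r)<0$. By (T3), at least a $\kappa$-fraction of the clauses are violated. In a violated clause all three values $P_{y_j}(r)$ are nonnegative, so its product is at least $1$. Hence $Q(r)\ge\kappa$.

If $\Gamma$ has density at least $1/2$, then at least a $2/5$-fraction of all $r$ lie in $\Gamma$ and have $C_\Pi(r)=0$. The estimate is then at least $2\kappa/5-1/m$, and the algorithm rejects.

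\emph{Completeness.} Let $1^\ell\in\cal L$, and guess the circuit $\Pi$ used to define $h$. Let $P$ be the expansion of Lemma~\ref{structure}, with $\delta=\kappa/10^4$. For a $Z$-variable $y$, consider all names $i$ of slots containing $y$. Choose one that minimizes $\E_r|P(r,i)-H(r,i)|$, and guess $P_y=P(\cdot,i)$. Call this minimum the \emph{error} of $y$; the $Y$-variables have error zero. Each slot has at least half its share of names, so the error averaged over the slots is at most $2\delta$.

Let $X$ be the set of $r$ at which some $P_y$ is irregular or exceeds $2$ in absolute value. Its density is at most $2^{m-m_0}2^{-\tau/2}$. So the tiles meeting $X$ form at most a $K^2\poly(m)2^{-\tau/2}=o(1)$ fraction of all tiles, and $\Gamma$ has density $1-o(1)$. Since $Q\le2^{O(\lambda^2)}$ everywhere, the set $X$ contributes $o(1)$ to $\E_rQ(r)$.

For $r\notin X$, every clause has a literal $y_j$ that is true under $(E(r),Z(r))$. Its factor is at most $3|P_{y_j}(r)+1|$, which is three times its distance from the intended value. The other two factors are at most $9$ each. Therefore
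\[
\E_rQ(r)\le243\cdot3\cdot2\delta+o(1)\le0.15\kappa.
\]
As $Q\ge0$, the estimate is at most $0.15\kappa+1/m$, and the algorithm accepts.

Thus ${\cal L}\in\NTIME[2^\ell/\ell]$, contradicting (T1).
\end{proof}

\section{Conclusion}

Several questions remain.
\begin{enumerate}
\item Can the exponents $3/2$ and $5/2$ of~\cite{KW16} be improved for a function in $\P$? The proof of Theorem~\ref{depth2} uses $\ENP$ only through Theorem~\ref{HV}, so equally rigid matrices with entries computable in $\poly(m)$ time would suffice.
\item Can the gate exponent $5/2$ be exceeded for $\LTF\circ\LTF$? Rounding $t$ live gates produces weights near $\sqrt t$. At $B\approx n$, Theorem~\ref{sym} gives the same exponents as Theorem~\ref{depth3}, so the two methods meet exactly there.
\item Can the factor $\gamma$ in Theorem~\ref{depth2} be removed? It enters only through Markov's inequality. A proof would have to handle the rare restrictions under which nearly all gates are live.
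\item Does Theorem~\ref{sym} hold for all large $n$? The refuter method of~\cite{CLW20} is a natural approach.
\end{enumerate}

\end{document}
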